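# Collapsing Completeness Notions for NP without Advice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study NP-complete sets under two worst-case hypotheses about $\mathrm E=\mathrm{DTIME}(2^{O(n)})$. The first is that E requires nondeterministic circuits of exponential size. The second is that E is not contained in $\text{io-NTIME}(2^{cn})/cn$ for any constant $c$.

1. If both hypotheses hold and subexponentially secure one-way functions exist, then every NP-complete set is complete under one-one, length-increasing reductions computable in deterministic polynomial time.
2. If both hypotheses hold, then for every NP set of density at most $2^{-n^{\Omega(1)}}$, a polynomial-time algorithm prints an $n$-bit string outside the set for every sufficiently large $n$.
3. Relative to an oracle, the first hypothesis holds and subexponentially secure one-way functions exist, but some NP-complete set is not complete under one-one reductions.

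Earlier collapses of this kind produced reductions that take advice or run in superpolynomial time. The second result removes the advice. The third shows that the customary assumptions cannot remove it by a relativizing proof.

## 1 Introduction

Hardness assumptions let us replace random choices by deterministic ones. If E requires large circuits, we can compute a polynomial-size list of strings, most of which are as good as random for a given efficient test [IW97, MV05, SU05]. For a decision problem this suffices, because we can take a majority vote over the list.

A many-one reduction cannot take a vote, since it must commit to one output. For this reason, applications of hardness assumptions to the structure of NP-complete sets have usually supplied the right choice as advice. In this paper we compute that choice in polynomial time.

### 1.1 One-One, Length-Increasing Reductions

Berman and Hartmanis [BH77] conjectured that all NP-complete sets are polynomial-time isomorphic. They showed that two sets are isomorphic if each reduces to the other by a function that is one-one, length-increasing, and efficiently invertible. One-way functions give good reason to doubt the third property [JY85, KMR95]. The first two are widely expected to hold for all NP-complete sets, and Berman [Ber77] proved them for the complete sets of exponential time.

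For NP, the known results enlarge the class of reductions. Agrawal [Agr02] obtained one-one, length-increasing P/poly reductions from subexponentially secure one-way permutations. Agrawal and Watanabe [AW09] obtained them from regular one-way functions, and obtained uniform reductions relative to a random oracle. Hitchcock and Pavan [HP07] derived length-increasing P/poly reductions from the measure hypothesis, and Buhrman et al. [BHHT10] shortened the advice. Gu, Hitchcock and Pavan [GHP10] derived length-increasing P/poly reductions from worst-case hypotheses, and length-increasing quasipolynomial-time reductions from one-way permutations.

The question behind this work, as posed in [GHP10], concerns ordinary polynomial time. Is every NP-complete set complete under one-one, length-increasing reductions? We know of no earlier answer from hypotheses that are believed to be true.

We show that the answer is yes under three hypotheses (Theorem 3.1). Two are standard: subexponentially secure one-way functions exist, and E requires nondeterministic circuits of exponential size. The third is

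$$\mathrm E\not\subseteq \text{io-NTIME}(2^{cn})/cn\qquad\text{for every constant }c.$$

It says that nondeterminism and a few bits of advice cannot bring all of E down to one fixed exponent. With DTIME in place of NTIME, it is provable by diagonalization. Theorem 5.1 shows that a relativizing proof cannot simply omit it.

If the two lower bounds hold against devices with a SAT oracle, then average-case hardness of NP can replace the one-way function (Theorem 3.3). These results do not decide the isomorphism conjecture. They show that, under the hypotheses, inversion is its only obstacle.

### 1.2 Single Strings versus Lists

The advice strings on which our reduction fails form an NP set of density $2^{-n^{\Omega(1)}}$. Our main technical result (Theorem 4.1) is that a polynomial-time algorithm can avoid any such set at all sufficiently large lengths. This theorem needs no cryptography. It also yields strings of nearly maximal time-bounded Kolmogorov complexity, rigid matrices, and binary codes approaching the Gilbert–Varshamov bound.

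Questions of this kind were raised in [RSW22, ILW23]. The closest work is that of Korten and Santhanam [KS25]. They assume lower bounds of the form $\mathrm{DTIME}(T)\not\subseteq\mathrm{DTIME}^{\mathrm{NP}}(T^\epsilon)/2^{\epsilon n}$ for suitable time bounds $T$, and build generators with very short seeds for uniform tests. From these they obtain random strings, solutions to uniform range avoidance, rigid matrices, and Ramsey graphs.

A short seed gives a short list of candidates. Our application needs a single candidate at every length, and we obtain one from lower bounds for E alone. In exchange, our density requirement is more restrictive. For example, we do not recover their Ramsey graphs.

Our hypotheses let us generate a sequence of mildly hard strings, each of which stays hard given its predecessors. Such a sequence resembles a block source of polynomially small entropy rate. Explicit condensers for block sources are known [DMOZ23, GLZ24], but at this rate the condenser of [GLZ24] needs polynomially many blocks. We can afford only a constant number, because each block raises the exponent of the running time. We combine four blocks using polynomial evaluation and an extractor of Li [Li15]. The analysis is an encoding argument in the style of Kleitman and Winston [KW82].

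## 2 Preliminaries

Let $\Sigma=\{0,1\}$. Logarithms have base 2, and "almost all" means all but finitely many. Reductions are deterministic polynomial-time many-one reductions unless we say otherwise. The *density* of $B\subseteq\Sigma^n$ is $|B|/2^n$. We identify $\Sigma^\ell$ with the field $\mathrm{GF}(2^\ell)$, which can be constructed in time polynomial in $\ell$ [Sho90]. The size of a circuit counts its wires.

A language $Q$ is in $\text{io-NTIME}(t)/a$ if some nondeterministic $O(t(n))$-time machine, given at most $a(n)$ bits of advice at length $n$, accepts exactly $Q\cap\Sigma^n$ for infinitely many $n$.

**Definition.** An *NP family* is a sequence of sets $B_n\subseteq\Sigma^{\lambda(n)}$ such that $\{\langle1^n,v\rangle\mid v\in B_n\}\in\mathrm{NP}$. Here $\lambda$ is polynomially bounded and computable in time polynomial in $n$. The family is *avoidable* if a polynomial-time algorithm, on input $1^n$, prints a member of $\Sigma^{\lambda(n)}\setminus B_n$ for almost all $n$.

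**Definition.** A polynomial-time function is a *subexponentially secure one-way function* if, for some $\epsilon>0$ and almost all $n$, no circuit of size $2^{n^\epsilon}$ inverts it on a random $n$-bit input with probability above $2^{-n^\epsilon}$.

We use the following known results.

**Theorem 2.1** ([HILL99]). *If a subexponentially secure one-way function exists, then there are $\epsilon>0$ and a polynomial-time function $G$ with $|G(s)|=2|s|$ such that, for almost all $m$, no circuit of size $2^{m^\epsilon}$ distinguishes $G(s)$ for uniform $s\in\Sigma^m$ from a uniform string with advantage above $2^{-m^\epsilon}$.*

Say that E is *hard for nondeterministic circuits* if some language in E requires nondeterministic circuits of size $2^{\epsilon n}$, for some $\epsilon>0$ and almost all $n$.

**Theorem 2.2** ([SU05, SU06]). *If E is hard for nondeterministic circuits, then a polynomial-time algorithm, given $1^s$, lists strings $g_1,\dots,g_P\in\Sigma^s$, with $P$ a power of two, that have the following property. For every nondeterministic circuit of size at most $s$, the fraction of the $g_i$ it accepts is within $1/10$ of its acceptance probability on a uniform input.*

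A circuit with fewer than $s$ inputs reads a prefix of $g_i$.

**Theorem 2.3** ([GS86] with Theorem 2.2). *Suppose E is hard for nondeterministic circuits, and let $R\in\mathrm{NP}$. Write $c(v,\ell)=|\{w\in\Sigma^\ell\mid\langle v,w\rangle\in R\}|$. There is $R'\in\mathrm{NP}$ such that, for all $v$, $\ell$ and positive integers $J$ written in binary,*

$$c(v,\ell)\ge 2J\ \Longrightarrow\ \langle v,1^\ell,J\rangle\in R'\ \Longrightarrow\ c(v,\ell)\ge J.$$

To obtain $R'$, run the Goldwasser–Sipser lower bound protocol with each $g_i$ as Arthur's message, and guess convincing replies to a majority of them.

**Theorem 2.4** ([GUV09]). *There is an integer $C$ such that, whenever $2\le 2p\le\nu$, there is a polynomial-time function $\Gamma:\Sigma^\nu\times\{1,\dots,D\}\to\Sigma^p$ with $D\le\nu^C$ and the following property. If $T\subseteq\Sigma^p$ has density at most $1/2$, then fewer than $2^{2p}$ strings $u$ satisfy $\Gamma(u,j)\in T$ for all $j$.*

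Here $\Gamma$ is an extractor for min-entropy $2p$ with error $1/4$ and seed length $O(\log\nu)$.

A random variable has *min-entropy at least $k$* if it takes no value with probability above $2^{-k}$. A pair $(X_1,X_2)$ is a *$(k,k)$-block source* if $X_1$ has min-entropy at least $k$, and so does $X_2$ conditioned on any value of $X_1$.

**Theorem 2.5** ([Li15, Theorem 1.4]). *There is $\beta>0$ such that, for all large $\ell$ and $\log^{12}\ell\le k\le\ell$, there is a polynomial-time function $\mathrm{Ext}:(\Sigma^\ell)^3\to\Sigma^{\lfloor0.9k\rfloor}$ with the following property. If $(X_1,X_2)$ is a $(k,k)$-block source, and $Y$ is independent of it and has min-entropy at least $k$, then $\mathrm{Ext}(X_1,X_2,Y)$ is within statistical distance $2^{-k^\beta}$ of uniform.*

The algorithms in the last two theorems are uniform in their parameters.

## 3 One-One, Length-Increasing Reductions

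Our hypotheses are the following.

**Hypothesis 1.** A subexponentially secure one-way function exists.

**Hypothesis 2.** E is hard for nondeterministic circuits.

**Hypothesis 3.** For every constant $c$, $\mathrm E\not\subseteq\text{io-NTIME}(2^{cn})/cn$.

Hypothesis 2 is the usual assumption for proving $\mathrm{AM}=\mathrm{NP}$. Hypotheses 2 and 3 both follow from a single statement: there is $\epsilon>0$ such that $\mathrm E\not\subseteq\text{io-NTIME}(2^{cn})/2^{\epsilon n}$ for every $c$. Assumptions of this form appear in [CT23, KS25].

This section uses Hypotheses 2 and 3 only through Theorem 4.1, which says that every NP family $B_n\subseteq\Sigma^n$ of density $2^{-n^{\Omega(1)}}$ is avoidable.

### 3.1 If One-Way Functions Exist

**Theorem 3.1.** *If Hypotheses 1, 2 and 3 hold, then every NP-hard set is NP-hard under one-one, length-increasing, polynomial-time reductions.*

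The proof uses the majority language of [GHP10], together with Agrawal's idea [Agr02] of controlling collisions by a generator and pairwise independent hashing.

*Proof.* Let $A$ be NP-hard and let $Q\in\mathrm{NP}$. Take $G$ and $\epsilon$ from Theorem 2.1. We may assume that $\epsilon$ is rational and less than 1. Let $L$ be the range of $G$, and define

$$S=\{\langle u,x,v\rangle\mid \mathrm{MAJ}[L(u),Q(x),L(v)]=1\}.$$

Since $S\in\mathrm{NP}$, there is a reduction $f$ from $S$ to $A$. Put $t=t(m)=\lfloor m^\epsilon/4\rfloor$.

**Lemma 3.2.** *For almost all $m$, every $x\in\Sigma^{\le t}$ and every string $y$,*

$$\Pr_{s\in\Sigma^m,\ v\in\Sigma^{2m}}\big[f(\langle G(s),x,v\rangle)=y\big]\le2^{-3t}.$$

We first finish the theorem using the lemma. View $r\in\Sigma^{6m}$ as a pair $(r_0,r_1)$ of elements of $\mathrm{GF}(2^{3m})$. For $x\in\Sigma^{\le t}$, let $\hat x$ be the string $1x$ padded with leading zeros to length $3m$. Split $r_0+r_1\hat x$ into $s_r(x)\in\Sigma^m$ and $v_r(x)\in\Sigma^{2m}$, and set

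$$g_r(x)=f(\langle G(s_r(x)),\,x,\,v_r(x)\rangle).$$

For uniform $r$, the pairs $(s_r(x),v_r(x))$ are uniform and pairwise independent.

Let $B_{6m}$ be the set of $r$ for which at least one of the following holds:

- (a) $g_r(x)=g_r(x')$ for some distinct $x,x'\in\Sigma^{\le t}$;
- (b) $|g_r(x)|\le t$ for some $x\in\Sigma^{\le t}$;
- (c) $v_r(x)\in L$ for some $x\in\Sigma^{\le t}$.

Let $B_n$ be empty when 6 does not divide $n$. Each condition has a short certificate, so $B$ is an NP family.

There are fewer than $2^{t+1}$ strings of length at most $t$. By Lemma 3.2 and a union bound, each of (a) and (b) has probability at most $2^{2t+2}2^{-3t}$. Condition (c) has probability at most $2^{t+1}2^{-m}$. Hence, for almost all $m$, the density of $B_{6m}$ is at most

$$2^{4-t}\le2^{-(6m)^{\epsilon/2}}.$$

By Theorem 4.1, we can compute in time polynomial in $m$ a string $r(m)\in\Sigma^{6m}$ that lies outside $B_{6m}$ for all $m\ge m_0$, where $m_0\ge2$ is a constant.

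Fix $m\ge m_0$. On $\Sigma^{\le t(m)}$, the function $g_{r(m)}$ is one-one and all its outputs are longer than $t(m)$. In each triple passed to $f$, the first component is in $L$ and the third is not. Therefore $x\in Q$ if and only if $g_{r(m)}(x)\in A$.

It remains to join these finite maps without creating collisions. Choose $c$ such that $|g_{r(m)}(x)|\le m^c$ for all $m\ge m_0$ and $x\in\Sigma^{\le t(m)}$. Choose an integer $c'\ge2$ such that $t(m^{c'})\ge m^c$ for all $m\ge2$, and let $m_{i+1}=m_i^{c'}$. Define

$$g(x)=g_{r(m_i)}(x),\qquad\text{where $i$ is least with }|x|\le t(m_i).$$

If $i>0$, then $t(m_{i-1})<|x|$, so $m_i$ is polynomial in $|x|$. Thus $g$ is a polynomial-time, length-increasing reduction from $Q$ to $A$.

The outputs produced with index $i$ are distinct, and their lengths lie in the interval $(t(m_i),t(m_{i+1})]$. These intervals are disjoint, so $g$ is one-one. ∎

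*Proof of Lemma 3.2.* We may assume that $|y|$ is within the polynomial output bound of $f$. Then a circuit of size polynomial in $m$, given $u$ and $v$, tests whether $f(\langle u,x,v\rangle)=y$.

Suppose $y\notin A$. Replace $v$ by $G(s')$ for an independent uniform $s'$. The triple now always belongs to $S$, so the test never succeeds.

Suppose $y\in A$. Replace $G(s)$ by a uniform $u\in\Sigma^{2m}$. The triple can belong to $S$ only if $u\in L$ or $v\in L$. So the test succeeds with probability at most $2^{1-m}$.

In either case, the replacement changes the probability by at most $2^{-m^\epsilon}$. The original probability is therefore at most $2^{-m^\epsilon}+2^{1-m}\le2^{-3t}$. ∎

The proof used $Q\in\mathrm{NP}$ only to obtain $f$. It therefore gives the same conclusion for the hard sets of $\Sigma_j^p$ ($j\ge1$), PSPACE and NEXP, since each of these classes contains $S$ whenever it contains $Q$.

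### 3.2 If NP is Hard on Average

The one-way function can be replaced by a hard distribution, at the price of stronger lower bounds for E.

**Hypothesis 4.** There are $L\in\mathrm{NP}$, $\epsilon>0$, and polynomial-time samplable distributions $D_m$, each on strings of a single length, with the following property. For almost all $m$, no circuit of size $2^{m^\epsilon}$ agrees with $L$ on $D_m$ with probability above $1/2+2^{-m^\epsilon}$.

**Theorem 3.3.** *Suppose Hypothesis 4 holds, and Hypotheses 2 and 3 hold even when the nondeterministic circuits and machines have a SAT oracle. Then the conclusion of Theorem 3.1 holds.*

*Proof.* Keep $A$, $Q$ and $t=\lfloor m^\epsilon/4\rfloor$ as before, with $\epsilon<1$ rational. Let $f$ reduce the NP language

$$S=\{\langle x,u_1,\dots,u_m\rangle\mid \text{all }u_i\in L,\ \text{ or }\ (x\in Q\text{ and some }u_i\in L)\}$$

to $A$. If some but not all of the $u_i$ are in $L$, then the tuple is in $S$ exactly when $x\in Q$.

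We prove the analogue of Lemma 3.2. Let $\eta=2^{-m^\epsilon}$ and $p=\Pr_{u\sim D_m}[u\in L]$. Constant circuits show that $|p-1/2|\le\eta$. Let $D^b$ be $D_m$ conditioned on $L(u)=b$. A polynomial-size circuit that accepts $D^b$ with probability $c_b$ agrees with $L$ with probability

$$pc_1+(1-p)(1-c_0)\ \ge\ \tfrac12+\tfrac12(c_1-c_0)-\eta.$$

Applying Hypothesis 4 to the circuit and its negation gives $|c_1-c_0|\le4\eta$. Since $D_m$ is a mixture of $D^0$ and $D^1$, the circuit distinguishes $D_m$ from either of them with advantage at most $4\eta$.

Now consider the event $f(\langle x,u_1,\dots,u_m\rangle)=y$. If $y\in A$, it is impossible when all $u_i$ come from $D^0$. If $y\notin A$, it is impossible when all come from $D^1$. Replacing the samples one at a time shows that, for independent samples from $D_m$, its probability is at most $4m\eta\le2^{-3t}$.

Let the sampler use $q(m)$ coins, where $q$ is an increasing polynomial. Work in $\mathrm{GF}(2^{mq(m)})$, and define $g_r(x)$ by using $r_0+r_1\hat x$ as the coins for the $m$ samples. Keep conditions (a) and (b). Replace (c) by the condition that, for some $x$, all or none of its samples are in $L$. This has probability at most $2^{t+2}(2/3)^m$.

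The bad strings $r$ again have density $2^{-|r|^{\Omega(1)}}$, and they now form an $\mathrm{NP}^{\mathrm{SAT}}$ family. The last sentence of Theorem 4.1 supplies $r(m)$, and the finite maps are joined as before. ∎

**Corollary 3.4.** *Under the hypotheses of Theorem 3.1 or Theorem 3.3, any two NP-complete sets reduce to each other by one-one, length-increasing reductions. In particular, the isomorphism conjecture can then fail only if $\mathrm P\ne\mathrm{UP}$.*

*Proof.* The first statement is immediate. If $\mathrm P=\mathrm{UP}$, the reductions are invertible in polynomial time [GS88], and [BH77] gives an isomorphism. ∎

## 4 Avoiding Small NP Sets

**Theorem 4.1.** *Assume Hypotheses 2 and 3, and let $\gamma>0$. Every NP family $B_n\subseteq\Sigma^n$ with $|B_n|\le2^{n-n^\gamma}$ for almost all $n$ is avoidable. If the two hypotheses hold against circuits and machines with a SAT oracle, then the same is true of $\mathrm{NP}^{\mathrm{SAT}}$ families.*

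We give the proof for NP families. The proof with a SAT oracle is identical, because Theorems 2.2 and 2.3 relativize and the algorithms we construct never test membership in the sets they avoid. Throughout, we ignore the finitely many $n$ at which a parameter is out of range.

We begin with two cases in which the sets are much smaller.

### 4.1 If the Sets have Polynomial Size

The first lemma uses the prime fingerprints of Buhrman, Fortnow and Laplante [BFL02].

**Lemma 4.2.** *Assume Hypothesis 3, and let $\delta>0$. Every NP family $B_n\subseteq\Sigma^{\lambda(n)}$ with $\lambda(n)\ge n^\delta$ and $|B_n|\le n^{O(1)}$ is avoidable.*

*Proof.* Write $\lambda=\lambda(n)$ and $m=\lfloor\log\lambda\rfloor$. Then $n$ and $2^m$ are polynomially related. For a language $Q$, let $v_n(Q)$ be its characteristic string at length $m$, padded with zeros to length $\lambda$.

Read strings as integers, and fix $v\in B_n$. The product of $|v-v'|$ over the other members $v'$ of $B_n$ has fewer than $\lambda|B_n|$ prime divisors. So for some prime $p\le n^{O(1)}$, the residue $v\bmod p$ identifies $v$ within $B_n$.

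Suppose $v_n(Q)\in B_n$. Give a nondeterministic machine $n$, such a prime $p$, and the residue as advice. On input $x\in\Sigma^m$, it guesses a string $v$ and a certificate that $v\in B_n$, checks the residue, and accepts if the bit of $v$ indexed by $x$ is 1. This machine accepts exactly $Q\cap\Sigma^m$. It uses time $2^{cm}$ and $cm$ bits of advice, for a constant $c$ that depends on $B$ and $\delta$ but not on $Q$.

Choose $Q\in\mathrm E$ outside $\text{io-NTIME}(2^{cn})/cn$. Since $m$ tends to infinity with $n$, we have $v_n(Q)\notin B_n$ for almost all $n$. Finally, $v_n(Q)$ is computable in time $2^{O(m)}=n^{O(1)}$. ∎

### 4.2 If the Sets have Low Rate

The next proof shortens a list of candidates with the help of a second hard string, and concatenates the candidates that remain. This strategy follows [KS25].

**Lemma 4.3.** *Assume Hypotheses 2 and 3. Let $0<\delta<1/2$ be rational and let $d=\lceil n^\delta\rceil$. Every NP family $B_n\subseteq\Sigma^{\lambda(n)}$ with $\lambda(n)\ge n$ and $|B_n|\le2^{\lambda(n)/d}$ is avoidable.*

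*Proof.* Let $M=\lfloor d/2\rfloor$ and $w=\lfloor\lambda/M\rfloor\ge2\lambda/d-1$. Divide the first $Mw$ bits of a string into $M$ blocks of length $w$. Let $B'_n\subseteq\Sigma^w$ consist of all blocks of members of $B_n$. This is an NP family, and its density is at most $M2^{1-\lambda/d}=o(1)$.

By Theorem 2.2, we can compute a list of $2^p=n^{O(1)}$ strings $g_i\in\Sigma^w$, indexed by $i\in\Sigma^p$, at most half of which are in $B'_n$. Apply Theorem 2.4 with $\nu=\lceil n^{\delta/(2C)}\rceil$. For large $n$ we have $2p\le\nu$ and $D\le M$. The sets

$$B''_n=\{u\in\Sigma^\nu\mid g_{\Gamma(u,j)}\in B'_n\text{ for all }j\le D\}$$

form an NP family with $|B''_n|<2^{2p}=n^{O(1)}$.

Use Lemma 4.2 to compute $u\notin B''_n$. Output $g_{\Gamma(u,1)}\cdots g_{\Gamma(u,D)}$, padded with zeros to length $\lambda$. One of its blocks is outside $B'_n$, so the output is outside $B_n$. ∎

### 4.3 The General Case

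*Proof of Theorem 4.1.* Take $\beta$ from Theorem 2.5, and fix a rational $\delta>0$ with $3\delta<\min\{\gamma,\beta,1\}$. Set

$$d=\lceil n^\delta\rceil,\qquad k=2n,\qquad \ell=2d^2k,\qquad h=8d^3,\qquad J=2^{2dk-1}.$$

Let $\mathrm{Ext}$ be the extractor for parameters $\ell$ and $k$, with its output cut to $n$ bits. For almost all $n$, and all sources as in Theorem 2.5,

$$\Pr[\mathrm{Ext}(X_1,X_2,Y)\in B_n]\le2^{-n^\gamma}+2^{-k^\beta}\le2^{-h}.\tag{1}$$

Our output will have the form

$$\mathrm{Ext}(a,b,\varphi(z)).$$

Here $\varphi$ is a polynomial of degree less than $k$ over $\mathrm{GF}(2^\ell)$, written with $k\ell$ bits. The strings $a$ and $b$ lie in $\Sigma^\ell$. The string $z$ lies in $\Sigma^d$, which we embed in the field by padding with zeros. We will choose $\varphi,a,b,z$ in this order. Define bad partial choices as follows.

- A triple $(\varphi,a,b)$ is *bad* if $\mathrm{Ext}(a,b,\varphi(z))\in B_n$ for at least $k$ strings $z$.
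- A pair $(\varphi,a)$ is *bad* if $(\varphi,a,b)$ is bad for at least $J$ strings $b$.
- A polynomial $\varphi$ is *bad* if $(\varphi,a)$ is bad for at least $J$ strings $a$.

**Lemma 4.4.** *For almost all $n$, at most $2^{k\ell/d}$ polynomials are bad.*

Assume the lemma for now. The bad triples form an NP family $B^3$, because $k$ is polynomial in $n$. By Theorem 2.3, there is an NP family $B^2$ that contains only bad pairs, and contains every pair with at least $2J$ extensions in $B^3_n$.

Apply Theorem 2.3 again, this time to $B^2$. We get an NP family $B^1$ that contains every $\varphi$ with at least $2J$ extensions in $B^2_n$, and contains only polynomials with at least $J$ such extensions. In particular, every member of $B^1_n$ is bad.

Note that $2J=2^{\ell/d}$. We make four choices.

1. By Lemma 4.4, $|B^1_n|\le2^{k\ell/d}$. Use Lemma 4.3 to compute $\varphi_n\notin B^1_n$.
2. Fewer than $2^{\ell/d}$ strings $a$ satisfy $(\varphi_n,a)\in B^2_n$. Use Lemma 4.3 to compute a string $a_n$ that is not among them.
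3. Fewer than $2^{\ell/d}$ strings $b$ satisfy $(\varphi_n,a_n,b)\in B^3_n$. Use Lemma 4.3 to compute a string $b_n$ that is not among them.
4. Fewer than $k$ strings $z$ satisfy $\mathrm{Ext}(a_n,b_n,\varphi_n(z))\in B_n$. Use Lemma 4.2 to compute a string $z_n$ that is not among them.

At each step the earlier choices are computable from $1^n$ in polynomial time, so the sets being avoided do form an NP family. Each step therefore runs in polynomial time and succeeds for almost all $n$. The string $\mathrm{Ext}(a_n,b_n,\varphi_n(z_n))$ lies outside $B_n$. ∎

*Proof of Lemma 4.4.* We give each bad polynomial a short description. Let $K=2^k$, and for $y\in\Sigma^\ell$ let

$$N(y)=\{(a,b)\in\Sigma^\ell\times\Sigma^\ell\mid\mathrm{Ext}(a,b,y)\in B_n\}.$$

A *row* of a set $U\subseteq\Sigma^\ell\times\Sigma^\ell$ is a nonempty set of the form $U\cap(\{a\}\times\Sigma^\ell)$. Call $U$ *balanced* if it is nonempty and every row has between $K$ and $|U|/K$ elements. The uniform distribution on a balanced set is a $(k,k)$-block source.

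Call $y$ *popular* for $U$ if $|U\cap N(y)|>2^{-h}|U|$. A balanced set has fewer than $K$ popular strings. Otherwise, taking $(X_1,X_2)$ uniform on $U$ and $Y$ independently uniform on the popular strings would contradict (1).

Fix a bad $\varphi$. For each bad triple $(\varphi,a,b)$, select a set of $k$ strings $z$ witnessing that it is bad. There are at most $2^{dk}$ possible sets. Apply the pigeonhole principle first to the strings $b$ for each bad pair $(\varphi,a)$, and then to the strings $a$. This yields a single $k$-element set $Z\subseteq\Sigma^d$ and a set

$$W\subseteq\bigcap_{z\in Z}N(\varphi(z))$$

with at least $J/2^{dk}$ rows, each of size at least $J/2^{dk}$. For large $n$,

$$J/2^{dk}=2^{dk-1}>2\ell K.\tag{2}$$

The description of $\varphi$ begins with $Z$, which takes $dk$ bits. Start with the balanced set $U=\Sigma^\ell\times\Sigma^\ell$, and process the strings $z\in Z$ in increasing order.

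- *Short step.* If $\varphi(z)$ is popular for $U$, write 0, followed by the $k$-bit rank of $\varphi(z)$ among the popular strings. Leave $U$ unchanged.
- *Long step.* Otherwise write 1, followed by the $\ell$ bits of $\varphi(z)$. Replace $U$ by $U\cap N(\varphi(z))$, and delete all rows with fewer than $K$ elements. Then, while the current $U$ has a row with more than $|U|/K$ elements, delete the first such row. Call each deletion of this last kind *heavy*.

After a long step, $U$ is either balanced or empty. We show that it is never empty.

A heavy deletion multiplies $|U|$ by less than $1-1/K$. Since $2^{2\ell}(1-1/K)^{2\ell K}<1$, there are at most $2\ell K$ heavy deletions in the entire process. Consider a row of $W$ that is still contained in $U$. It survives intersection with $N(\varphi(z))$. By (2), it also keeps the corresponding row of $U$ from having fewer than $K$ elements. So it can be lost only through a heavy deletion. Again by (2), $W$ has more than $2\ell K$ rows, and one of them survives to the end.

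Thus $U$ is balanced before every step, and the rank written in a short step fits in $k$ bits. Each long step multiplies $|U|$ by at most $2^{-h}$, so there are at most $2\ell/h=k/(2d)$ long steps. For large $n$, the description has length at most

$$dk+k+k^2+\frac{k}{2d}\,\ell\ =\ dk+k+k^2+dk^2\ \le\ 2dk^2\ =\ \frac{k\ell}{d}.$$

Pad it with zeros to exactly $k\ell/d$ bits.

The updates to $U$ depend only on $B_n$ and the values already described. They do not depend on $W$. A decoder can therefore repeat the process and recover $\varphi(z)$ for every $z\in Z$. These $k$ values determine $\varphi$, so distinct bad polynomials have distinct descriptions. ∎

**Corollary 4.5.** *Under Hypotheses 2 and 3, each of the following can be computed from $1^n$ in deterministic polynomial time, for almost all $n$:*

1. *for fixed $c$ and rational $\gamma\in(0,1)$, an $n$-bit string whose $n^c$-time-bounded Kolmogorov complexity is at least $n-n^\gamma$;*
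2. *an $n\times n$ matrix over $\mathrm{GF}(2)$ that differs in more than $n^2/10$ entries from every matrix of rank at most $n/10$;*
3. *for fixed rationals $0<\rho<1/2$ and $0<R<1-H(\rho)$, where $H$ is binary entropy, a generator matrix of a binary linear code with length $n$, dimension $\lceil Rn\rceil$, and distance greater than $\rho n$.*

*Proof.* In each case failure has an NP certificate: a short program, a decomposition into a low-rank and a sparse matrix, or a nonzero message whose encoding has low weight. By counting, the failing objects have densities at most $2^{1-n^\gamma}$, $2^{-\Omega(n^2)}$ and $2^{-\Omega(n)}$, respectively. Index the objects by their bit length, which is at most $n^2$, and apply Theorem 4.1. ∎

## 5 Separation Relative to an Oracle

Hypotheses 1 and 2 alone do not give the conclusion of Theorem 3.1 by any relativizing argument.

**Theorem 5.1.** *There is an oracle relative to which Hypotheses 1 and 2 hold and some NP-complete set is not complete under one-one reductions.*

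An oracle will be a pair $O=(R,F)$, where $R\subseteq\Sigma^*$ and $F$ is a function with $|F(w)|=3|w|$. Such a pair is coded as a set in the usual way. Let $H^O$ be the bounded halting problem for nondeterministic oracle machines, with the time bound in unary. It is complete for $\mathrm{NP}^O$, and membership of $w$ depends only on queries shorter than $w$. As in [KMR95], we consider the image

$$A^O=F(H^O)\in\mathrm{NP}^O.$$

To *plant a collision at length $m$* is to choose distinct $w,w'\in H^O\cap\Sigma^m$ and a string $y\in\Sigma^{3m}$ outside the range of $F$, and to reset both $F(w)$ and $F(w')$ to $y$.

**Lemma 5.2.** *With probability 1 over a uniformly random $O$, the following holds for every polynomial-time oracle transducer $g$ and every $N$. If $g^O$ is a one-one map from $\Sigma^*$ into $A^O$, then a collision can be planted at some length at least $N$ so that $g$ is no longer one-one.*

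*Proof of Theorem 5.1.* With probability 1, a random $O$ has the following four properties.

First, $F$ is one-one at almost all lengths, because a collision at length $m$ has probability at most $2^{-m}$.

Second, every finite modification of $O$ satisfies the conclusion of Lemma 5.2. There are countably many ways to reset finitely many values, and under each of them the preimage of a null set is null.

Third, the language $\{v\mid v0^{2^{|v|}}\in R\}$ witnesses Hypothesis 2. A nondeterministic oracle circuit of size $2^{n/2}$ cannot query the bits that define this language at length $n$. It is therefore correct with probability $2^{-2^n}$, and there are only $2^{O(n2^{n/2})}$ such circuits.

Fourth, a random length-preserving function read from $R$ witnesses Hypothesis 1. By [DGK17], a computationally unbounded inverter with $\sigma$ bits of oracle-dependent advice and $\tau$ queries succeeds with probability $O((\sigma+n)\tau/2^n)$. Fix $F$ and the unused part of $R$, and let the advice describe the best circuit of size $2^{n/5}$. Markov's inequality and the Borel–Cantelli lemma give the claim.

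Fix such an $O$, and enumerate the transducers as $g_1,g_2,\dots$. Start with $N_1=1$. At stage $i$, if $g_i$ is a one-one map from $\Sigma^*$ into the current set $A$, plant a collision at a length at least $N_i$ to destroy this property. In either case, the failure of $g_i$ now depends on finitely many oracle values. Choose $N_{i+1}$ larger than $N_i$, the lengths of the corresponding queries, and the length of any collision just planted.

Let $O^*$ be the limit oracle. No one-one reduction maps $\Sigma^*$ to $A^{O^*}$. At almost all lengths, the only possible collision of the new $F$ is a planted one. Both of its strings remain in $H^{O^*}$, since later changes occur at greater lengths. So $F$, corrected on finitely many inputs, reduces $H^{O^*}$ to $A^{O^*}$, and $A^{O^*}$ is complete.

Finally, $O^*$ differs from $O$ in at most two values of $F$ at each length. By hardwiring these values, we can simulate a circuit of size $s$ with oracle $O^*$ by a circuit of size $s^{O(1)}$ with oracle $O$. The witnesses for Hypotheses 1 and 2 were computed from $R$, which has not changed. Both hypotheses therefore hold relative to $O^*$. ∎

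*Proof of Lemma 5.2.* It suffices to treat one transducer $g$. Let $q=q(n)$ bound its running time on $\Sigma^n$, and put $\eta=1/(qn^2)$. Let $Y(x,w)$ be the set of $y\in\Sigma^{3|w|}$ such that $g(x)$ outputs $y$ after $F(w)$ is reset to $y$. Call $x\in\Sigma^n$ *exceptional* if $g^O(x)=F(w)$ for some $w$ such that $|w|\ge n/2$ and $Y(x,w)$ has density below $\eta$.

Fix $x$. Both $Y(x,w)$ and the event that $g(x)$ queries $F(w)$ are determined by the oracle values other than $F(w)$. Moreover, $g^O(x)=F(w)$ exactly when $F(w)\in Y(x,w)$. Summing over $w$, the probability that a queried $w$ makes $x$ exceptional is at most $q\eta=1/n^2$.

Conditioned on the run of $g(x)$, an output of length $3m$ equals $F(w)$ for an unqueried $w$ with probability at most $2^{-2m}$. Hence $x$ is exceptional with probability at most $1/n^2+2^{-n}$. By Markov's inequality and Borel–Cantelli, with probability 1, at most a quarter of $\Sigma^n$ is exceptional for almost all $n$.

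Now suppose $g^O$ is a one-one map into $A^O$, and take $n\ge2N$ large. For each $x\in\Sigma^n$, choose $w_x\in H^O$ with $g^O(x)=F(w_x)$. The $w_x$ are distinct, so at most $2^{n/2+1}$ of them are shorter than $n/2$. Therefore there are at least $2^{n-1}/q$ nonexceptional strings $x$ whose $w_x$ have a common length $m\ge n/2$.

For each such $x$, the part of $Y(x,w_x)$ outside the range of $F$ has density at least $\eta-2^{-2m}\ge\eta/2$. By averaging, there are a string $y$ outside the range and a set $X$ of these strings $x$ such that $y\in Y(x,w_x)$ for all $x\in X$, and

$$|X|\ge\eta2^{n-2}/q>2q+1.$$

For distinct $x,x'\in X$, draw an arc from $x$ to $x'$ if $g(x)$ queries $F(w_{x'})$ after $F(w_x)$ is reset to $y$. There are at most $q|X|<\binom{|X|}2$ arcs. So some pair $x,x'$ has no arc in either direction.

Reset both $F(w_x)$ and $F(w_{x'})$ to $y$. Neither computation sees the change made for the other, and so $g(x)=g(x')=y$. ∎
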